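\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\PP}{{\bf P}}
\newcommand{\EE}{{\bf E}}
\newcommand{\Z}{{\bf Z}}
\begin{document}

\begin{center}
{\Large \bf An anisotropic Edwards--Anderson model on $\Z^d$:\\[1mm]
Chaotic pairs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the nearest-neighbour Ising model on $\Z^d$, $d\geq 4$, with
independent Gaussian couplings whose mean is positive in at least three
directions and zero in the remaining ones. For small variance and low
temperature we determine its metastate with periodic boundary conditions.
The metastate has no atoms, each of its states consists of a single pair of
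pure states, and two independent samples are incongruent. Hence the chaotic
pairs scenario of Newman and Stein does occur in a short-range model with
independent couplings. The multiplicity of states persists in a random
magnetic field. We also show that any two distinct low temperatures select
different states with probability bounded away from zero.
\end{abstract}

\section{Introduction.}

Let $3\leq k<d$ and write $\Z^d=\Z^k\times\Z^{d-k}$. The sets
$\Z^k\times\{n\}$, $n\in\Z^{d-k}$, are called {\it layers}. A
nearest-neighbour edge is {\it horizontal} if it lies in a layer, and {\it
vertical} otherwise. Let $g=(g_e,g_x)$ be independent standard Gaussian
variables attached to the edges and the sites, with law $\PP$. For spins
$\sigma_x=\pm1$ and an edge $e=\{x,y\}$ put $\sigma_e=\sigma_x\sigma_y$. We
study the Hamiltonian
\begin{equation}\label{H}
H_g(\sigma)=-\sum_{e\ {\rm horizontal}}\sigma_e
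-\varepsilon\sum_e g_e\sigma_e-h\sum_x g_x\sigma_x ,
\end{equation}
where $\varepsilon>0$ and $h\geq0$. This is the Edwards--Anderson model
\cite{EA} in which the horizontal couplings have mean one and the vertical
couplings have mean zero. Every plaquette with a vertical side is frustrated
with probability $1/2$.

Let $T_L$ be the torus obtained from the box of side $L$ centred at the
origin, and let $\mu_L=\mu_{L,\beta}$ be the probability measure on
$\{\pm1\}^{T_L}$ proportional to $e^{-\beta H_g}$. Configurations are
extended periodically, so that $\mu_L$ is a random measure on
$\{\pm1\}^{\Z^d}$. Our aim is to describe it as $L\to\infty$.

We first recall the relevant notions. A Gibbs state is {\it pure} if it is
trivial on the tail $\sigma$-field. Two states $\rho,\rho'$ are {\it
incongruent} if, for some $c>0$, the edges with
$|\rho(\sigma_e)-\rho'(\sigma_e)|\geq c$ have positive density. If
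$(g,\mu_L)$ converges in law along a subsequence to $(g,\Gamma)$, then the
conditional law $\kappa_g$ of $\Gamma$ given $g$ is called a {\it metastate}
(Aizenman and Wehr \cite{AW}, Newman and Stein \cite{NS2}). It records which
states are seen in large volumes when the boundary condition is chosen without
knowledge of the couplings.

It is an old question whether a short-range disordered system can show
infinitely many incongruent states in this way. Fisher and Huse \cite{FH}
argued that realistic spin glasses do not. Newman and Stein \cite{NS2, NS3}
formulated an alternative, the {\it chaotic pairs} scenario. In it the
metastate is spread over infinitely many states, each of which is a mixture of
just two pure states related by the global spin flip. Our result is that the
model (\ref{H}) has such a phase.

For $\tau\in\{\pm1\}^{\Z^{d-k}}$ and a site $x$ of the layer $n$ we write
$\tau_x=\tau_n$. We call a random $\tau$ {\it uniform} if the $\tau_n$ are
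independent fair signs.

\begin{theo}\label{T}
There are $\varepsilon_0>0$ and $\beta_0<\infty$, depending only on $d$, such
that the following holds for $0<\varepsilon\leq\varepsilon_0$,
$0\leq h\leq\varepsilon$ and $\beta_0\leq\beta<\infty$.

\medskip\noindent
i) There is a measurable, translation covariant family of measures
$\rho_g^\tau$ such that for every $\tau$ and almost every $g$ the measure
$\rho_g^\tau$ is a pure Gibbs state, and for all $x$
\begin{equation}\label{ord}
\EE\,\rho_g^\tau\{\sigma_x\neq\tau_x\}\leq 0.01 .
\end{equation}

\noindent
ii) As $L\to\infty$, the pair $(g,\mu_L)$ converges in law to
$(g,\Gamma_g^\tau)$, where $\tau$ is uniform and independent of $g$, and
\begin{equation}\label{Gam}
\Gamma_g^\tau=\left\{\begin{array}{ll}
\frac12\left(\rho_g^\tau+\rho_g^{-\tau}\right), & \mbox{ if } h=0,\\[2mm]
\rho_g^\tau, & \mbox{ if } h>0 .
\end{array}\right.
\end{equation}
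If $h=0$, then $\rho_g^{-\tau}$ is the spin flip of $\rho_g^\tau$.

\medskip\noindent
iii) Let $m$ be the average of $\sigma_e$ over the $L^k$ edges of $T_L$
which join two fixed neighbouring layers. Then $|\mu_{L,\beta}(m)|$ converges
in probability to a constant which is at least $0.96$, and for every finite
$\beta'\geq\beta_0$ with $\beta'\neq\beta$
\begin{equation}\label{chaos}
\liminf_{L\to\infty}\PP\big\{\mu_{L,\beta}(m)\,\mu_{L,\beta'}(m)<0\big\}>0 .
\end{equation}
\end{theo}

By part ii) the periodic metastate is unique: $\kappa_g$ is the law of
$\Gamma_g^\tau$ for uniform $\tau$. This has the following consequences.

\begin{cor}\label{C}
Under the assumptions of Theorem \ref{T}, for almost every $g$ two independent
samples from $\kappa_g$ are almost surely incongruent. In particular
$\kappa_g$ has no atoms. Furthermore, along any deterministic sequence
$L_j\to\infty$, almost surely every state in the support of $\kappa_g$ is a
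limit point of $\mu_{L_j}$.
\end{cor}

The last statement is a strong form of the chaotic size dependence of
\cite{NS1}.

\begin{rem}
The theorem does not decide which scenario holds when all couplings have mean
zero, and it says nothing about $d=3$. It shows that no argument which applies
to all nearest-neighbour Ising models with independent Gaussian couplings and a
translation invariant law can exclude chaotic pairs. Nor can such an argument
exclude infinitely many states in a random field.
\end{rem}

\begin{rem}
The disorder is essential. For $\varepsilon=h=0$ the layers are independent
ferromagnets. There are still uncountably many pure states, but a large volume
contains all of them at once, and every metastate is a point mass.
\end{rem}

The closest earlier work is that of White and Fisher \cite{WF}. They gave a
real-space picture of a phase with infinitely many states, and argued without
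proofs that it occurs in certain models built from ordered components which
are coupled weakly and at random. The model (\ref{H}) is of this kind, and we
do not claim the heuristic mechanism as new.

Metastates have been computed rigorously for mean-field models by K\"ulske
\cite{K}, and Bovier, van Enter and Niederhauser \cite{BEN} found chaotic
pairs in a Gaussian Hopfield model. On the lattice, van Enter, Neto\v cn\'y
and Schaap \cite{ENS} proved chaotic size dependence for the Ising ferromagnet
with random boundary conditions, where only two states are involved. The
highly disordered model of \cite{NS0} concerns ground states, with couplings
rescaled according to the volume. We know of no published proof of chaotic
pairs, or of an atomless periodic metastate, for a short-range Ising model on
$\Z^d$ with independent couplings at positive temperature. Part iii) is a form
of the chaos in temperature predicted for spin glasses by Bray and Moore
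\cite{BM}; see \cite{P} for a theorem in the mean-field case.

The proof goes as follows. Each layer orders, although its neighbours act on
it like a random field. To show this we use the argument of Ding and Zhuang
\cite{DZ} for the random field Ising model, in which spins and disorder are
flipped together, and the multiscale counting of Chalker \cite{Ch} and Fisher,
Fr\"ohlich and Spencer \cite{FFS}. A layer can then be treated as one {\it
macro-spin} $\tau_n$. We extend the contour estimate from a single contour to
chains of contours which pass through many layers. With van den Berg's
disagreement argument \cite{vdB} this shows that the macro-spins determine the
state, and no correlation inequality or cluster expansion is needed. Finally,
two neighbouring macro-spins interact through $L^k$ random couplings, whose
sum is of order $L^{k/2}$. This interaction freezes their relative
orientation, but it is asymptotically independent of the couplings in any
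fixed window.

\section{Proof}

Throughout, $C$ and $c$ denote positive constants which depend only on $d$.
We write $P_L$ and $E_L$ for probability and expectation when $g$ has law
$\PP$ and, given $g$, $\sigma$ has law $\mu_L$. We always take $L$ large.

\subsection{Contours and macro-spins.}

For a set of sites $A$ let $\partial A$ be the set of {\it horizontal} edges
with exactly one endpoint in $A$. Let $\sigma^A$ be $\sigma$ with the spins in
$A$ reversed. Let $g^A$ be obtained from $g$ by changing the sign of $g_x$ for
$x\in A$, and of $g_e$ for every edge, horizontal or vertical, with exactly
one endpoint in $A$. The last two sums in (\ref{H}) are invariant under
\begin{equation}\label{flip}
(g,\sigma)\mapsto(g^A,\sigma^A).
\end{equation}
If $A$ is a union of layers, so is the first sum, and (\ref{flip}) is a
symmetry of $P_L$.

Let $D(\sigma)$ be the set of horizontal edges with $\sigma_e=-1$. Let $Z(g)$
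be the partition function on $T_L$, and put
\[
\Delta_A=\beta^{-1}\big(\log Z(g^A)-\log Z(g)\big),\qquad A\subset T_L .
\]
If $\partial A\subset D(\sigma)$, then
$H_{g^A}(\sigma^A)=H_g(\sigma)-2|\partial A|$. Summing over such $\sigma$
gives
\begin{equation}\label{Pei}
\mu_L\{\partial A\subset D(\sigma)\}\leq
\exp\{-2\beta|\partial A|+\beta\Delta_A\}.
\end{equation}
This bound and the next lemma are the argument of \cite{DZ}, adapted to
(\ref{H}).

\begin{lem}\label{L1}
For all distinct $A,B\subset T_L$ and $u>0$
\[
\PP\{|\Delta_A-\Delta_B|>u\}\leq
2\exp\left\{-\frac{u^2}{8(2d+1)\varepsilon^2|A\triangle B|}\right\}.
\]
The same holds if the sum defining $Z$ is restricted to a fixed nonempty set
of configurations.
\end{lem}

\noindent{\bf Proof.}
Since $g^B$ has the law of $g$ and $g^A=(g^B)^{A\triangle B}$, we may take
$B=\emptyset$. At most $(2d+1)|A|$ variables change sign in $g^A$. Given all
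other variables, $\Delta_A$ is an odd function of these, so its mean is zero.
Its partial derivatives are at most $2\varepsilon$ in absolute value. The
claim is now the Gaussian concentration inequality for Lipschitz functions.
\hfill$\Box$

\bigskip

Call two horizontal edges adjacent if they are sides of one unit square in a
layer. A {\it contour} of $\sigma$ is a connected component of $D(\sigma)$ for
this relation. A contour contains an even number of the sides of every unit
square in its layer. Hence a finite contour $\gamma$ in $\Z^d$ equals
$\partial I(\gamma)$ for a unique finite subset $I(\gamma)$ of that layer. The
set $I(\gamma)$ lies in the smallest box containing $\gamma$, and the sides of
this box have length at most $|\gamma|$. We shall use the following two facts,
where sets of sites are connected in the nearest-neighbour sense.

\medskip\noindent
(F1) The endpoints of the edges of a contour $\gamma$ form a connected set of
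at most $2|\gamma|$ sites.

\smallskip\noindent
(F2) Every site of $I(\gamma)$ is joined to this set by a path of at most
$d|\gamma|$ sites.

\medskip

A configuration on $T_L$ is {\it regular} if all its contours have fewer than
$L/10$ edges. Such contours do not wind around the torus, so the periodic
extension has only finite contours. The quantity
\begin{equation}\label{tau}
\sigma_x\,(-1)^{\#\{\gamma:\ x\in I(\gamma)\}}
\end{equation}
then takes the same value at both ends of every horizontal edge. Its value on
the layer $n$ is the {\it macro-spin} $\tau_n=\tau_n(\sigma)$. For
irregular $\sigma$ we put $\tau\equiv1$. For regular $\sigma$, reversing a
layer reverses its macro-spin, and every site with $\sigma_x\neq\tau_x$ lies
in some $I(\gamma)$.

\subsection{On the length of chains of contours.}

A set of sites {\it covers} a set of edges if it contains all their endpoints.
Put $K=12d$. For a site $x$ and $N\geq1$ let ${\cal B}_N(x)$ be the following
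event:

\medskip\noindent
{\it there is a finite set $A$ with $\partial A\subset D(\sigma)$ and
$|\partial A|=N$, such that $\partial A$ is covered by a connected set of at
most $KN$ sites which contains $x$.}

\medskip\noindent
We use this definition both in $T_L$ and in $\Z^d$. The set $A$ may meet many
layers.

\begin{prop}\label{P1}
There are $\varepsilon_0>0$ and $\beta_0<\infty$ such that, for
$h\leq\varepsilon\leq\varepsilon_0$ and $\beta\geq\beta_0$, the events
${\cal B}_N(x)$ in $T_L$ satisfy
\begin{equation}\label{BN}
P_L({\cal B}_N(x))\leq10^{-3}e^{-\sqrt N}
\end{equation}
for all $x$ and $N$. Moreover, $P_L\{\sigma\mbox{ is regular}\}\to1$ as
$L\to\infty$.
\end{prop}

Replacing $A$ by its complement within one layer does not change
$\partial A$. So it is enough to consider the class ${\cal A}$ of those
$A\subset T_L$ which contain at most half of each layer, have
$|\partial A|=N$, and have $\partial A$ covered as above. We add the empty set
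to ${\cal A}$ and use the metric $|A\triangle B|^{1/2}$. Let ${\cal N}(r)$ be
the least number of balls of radius $r$ which cover ${\cal A}$.

\begin{lem}\label{L2}
We have
\[
|{\cal A}|\leq e^{CN},\qquad {\rm diam}\,{\cal A}\leq CN^{3/4},\qquad
\int_0^\infty\sqrt{\log{\cal N}(r)}\,dr\leq CN .
\]
\end{lem}

\noindent{\bf Proof.}
There are at most $e^{CN}$ connected sets of at most $KN$ sites containing
$x$, and each covers at most $dKN$ edges. Given $\partial A$, the set $A$ is
determined up to taking complements in at most $N$ layers. This proves the
first bound.

Let $A_n$ be the part of $A$ in the layer $n$. The isoperimetric inequality on
the $k$-dimensional torus gives $|A_n|^{(k-1)/k}\leq C|\partial A_n|$. Put
$\ell_0=\min\{L,\lfloor N^{1/(k-1)}\rfloor\}$. Then $|A_n|^{1/k}\leq C\ell_0$,
and therefore
\begin{equation}\label{vol}
|A|\leq C\ell_0N\leq CN^{3/2}.
\end{equation}
This proves the second bound.

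Now fix an integer $1\leq\ell\leq\ell_0$. Cut the cycle of length $L$ into
arcs with between $\ell$ and $2\ell$ sites. Products of arcs divide each layer
into cells. For $v\in\{0,\ldots,\ell-1\}^k$, mark in each cell the site
obtained by adding $v$ to its first corner. Let $A^v$ be the union of the
cells whose marked site is in $A$. The {\it grid} is the union of all
horizontal axis-parallel lines through marked sites. It is connected within
each layer. Let $M$ be the set of edges of $\partial A$ on the grid.

Choose $v$ uniformly. A horizontal edge lies on the grid with probability at
most $\ell^{1-k}$. Next, join every ordered pair of sites of a cell by the path
which changes the coordinates one after another. Each edge is used by at most
$(2\ell)^{k+1}$ pairs, so the mean of $|A\triangle A^v|$ is at most
$\ell^{-k}(2\ell)^{k+1}N$. By Markov's inequality there is a $v$ with
\begin{equation}\label{appr}
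|A\triangle A^v|\leq C\ell N,\qquad |M|\leq q:=\lfloor3N\ell^{1-k}\rfloor .
\end{equation}
Note that $q\geq3$. In a layer containing no edge of $M$, the set $A^v$ is
empty or full. We replace it there by the empty set. This keeps (\ref{appr})
true, because $A$ contains at most half of the layer. The resulting set is
determined by $v$, by $M$, and by one bit for each layer which meets $M$.

To count the sets $M$, walk from $x$ around a spanning tree of the covering
set. This takes at most $2KN$ steps. List the edges of $M$ in the order in
which their initial endpoints are first visited. The successive displacements
between these endpoints, completed by zeros, form a vector in $\Z^{dq}$ whose
$\ell^1$-norm is at most $2KN$. The number of approximating sets is therefore
at most
\[
\ell^k\,2^q\,(q+1)\,k^q\,2^{dq}\binom{2KN+dq}{dq}\leq\exp\{Cq\log(2\ell)\}.
\]
Two members of ${\cal A}$ with the same approximating set are at distance at
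most $C\sqrt{\ell N}$. Hence
\[
\log{\cal N}\big(C\sqrt{\ell N}\big)\leq CN\ell^{1-k}\log(2\ell).
\]
We use this for $\ell=1,2,4,\ldots$ up to $\ell_0$, the bound on $|{\cal A}|$
for smaller radii, and (\ref{vol}) for larger ones. The integral is at most
\[
CN+CN\sum_{\ell=1,2,4,\ldots}\ell^{1-k/2}\sqrt{\log(2\ell)},
\]
and the series converges because $k\geq3$.
\hfill$\Box$

\bigskip

We shall apply Dudley's inequality in the following form.

\medskip\noindent
{\bf Theorem} [\cite{V}, Theorem 8.1.6] {\it Let $(X_A)$ be random variables
indexed by a finite metric space $({\cal A},{\rm dist})$, such that
$\PP\{|X_A-X_B|>u\}\leq2\exp\{-u^2/(b\,{\rm dist}(A,B))^2\}$ for all $A\neq B$
and $u>0$. Then for every $u\geq0$, with probability at least $1-2e^{-u^2}$,
\[
\max_{A,B}|X_A-X_B|\leq C_0\,b\left(\int_0^\infty\sqrt{\log{\cal N}(r)}\,dr
+u\,{\rm diam}\,{\cal A}\right),
\]
where $C_0$ is an absolute constant.}

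\medskip\noindent
{\bf Proof of Proposition \ref{P1}.}
Take $X_A=\Delta_A$ and $u=4N^{1/4}$, and recall that $\Delta_\emptyset=0$. By
Lemmas \ref{L1} and \ref{L2},
\[
\PP\Big\{\max_{A\in{\cal A}}\Delta_A>C\varepsilon N\Big\}\leq2e^{-16\sqrt N}.
\]
Choose $\varepsilon_0$ with $C\varepsilon_0\leq1$. Then (\ref{Pei}) gives
\[
P_L({\cal B}_N(x))\leq2e^{-16\sqrt N}+e^{CN-\beta N},
\]
which implies (\ref{BN}) if $\beta_0$ is large.

Suppose $\sigma$ is irregular. Let $D'$ be the union of its contours with at
least $L/10$ edges, and let $N=|D'|\geq L/10$. The set $D(\sigma)$ is the
boundary of $\{y:\sigma_y=-1\}$, and each shorter contour is a boundary as
well. Taking symmetric differences, we get $D'=\partial A$ for some
$A\subset T_L$. There are at most $10N/L$ contours in $D'$, and each can be
joined to $x$ by at most $dL$ sites. By (F1), $D'$ is covered by a connected
set of at most $2N+10dN\leq KN$ sites containing $x$. So ${\cal B}_N(x)$
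occurs for some $N\geq L/10$, and the last claim follows from (\ref{BN}).
\hfill$\Box$

\bigskip

From now on the parameters are as in Theorem \ref{T}, with these
$\varepsilon_0$ and $\beta_0$.

\subsection{Gibbs states with given macro-spins.}

This subsection is deterministic. We call a configuration $\sigma$ on $\Z^d$
{\it $\tau$-ordered} if

\medskip\noindent
(O1) every site with $\sigma_x\neq\tau_x$ lies in $I(\gamma)$ for some finite
contour $\gamma$ of $\sigma$;

\smallskip\noindent
(O2) for every $x$, only finitely many of the events ${\cal B}_N(x)$ occur.

\medskip\noindent
A Gibbs state is $\tau$-ordered if almost all its configurations are.

\begin{lem}\label{L3}
For any $g$ and $\tau$ there is at most one $\tau$-ordered Gibbs state. If it
exists, it is pure.
\end{lem}

\noindent{\bf Proof.}
Let $\sigma$ and $\sigma'$ be $\tau$-ordered. We claim that the set of sites
where they differ has no infinite component. Suppose it contains an infinite
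self-avoiding path starting at $x$. At each site of the path, one of
$\sigma,\sigma'$ differs from $\tau$. By (O1) this site lies inside a finite
contour of $\sigma$ or of $\sigma'$.

Put $y_1=x$. Given $y_j$, choose such a contour $\gamma_j$ with
$y_j\in I(\gamma_j)$. Let $z_j$ be the last site of the path in $I(\gamma_j)$,
and let $y_{j+1}$ be the next site. The contours $\gamma_j$ are distinct. Join
$y_j$ and $z_j$ to $\gamma_j$ as in (F2). This shows that
$\gamma_1,\ldots,\gamma_j$ are covered by a connected set which contains $x$
and has at most $(2+2d)\sum_{i\leq j}|\gamma_i|$ sites.

The contours taken from one of the two configurations have total length
$N\geq\frac12\sum_{i\leq j}|\gamma_i|$. They are disjoint, so their union is
the boundary of the symmetric difference of their interiors. As $4+4d\leq K$,
that configuration belongs to ${\cal B}_N(x)$, with $N\geq j/2$. Since $j$ is
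arbitrary, this contradicts (O2), and the claim is proved.

Now let $\rho,\rho'$ be $\tau$-ordered Gibbs states. We argue as in
\cite{vdB}. Sample $(\sigma,\sigma')$ from $\rho\otimes\rho'$, and let $f$
depend on the spins in a finite set $\Lambda$. Let $S$ be the union of the
components of $\{y:\sigma_y\neq\sigma'_y\}$ which meet $\Lambda$. It is
finite. On the event $\{S=S_0\}$ the two configurations agree on the outer
boundary of $S_0$. By the DLR equations, exchanging them on $S_0$ preserves
the restriction of $\rho\otimes\rho'$ to this event. The exchange turns
$f(\sigma)$ into $f(\sigma')$. Summing over $S_0$ gives $\rho(f)=\rho'(f)$.

Finally, let $T$ be a tail event with $\rho(T)>0$. Then $\rho(\cdot\mid T)$ is
a $\tau$-ordered Gibbs state. It equals $\rho$, so $\rho(T)=1$.
\hfill$\Box$

\subsection{Proof of Theorem \ref{T} at a fixed temperature.}

Let $\nu_L$ be the law of $(\sigma,\tau(\sigma))$ under $\mu_L$. It is a
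random element of a compact space of measures. Consider a subsequence along
which $(g,\nu_L)$ converges in law to some $(g,\nu)$. Given $(g,\nu)$, sample
$(\sigma,\tau)$ from $\nu$, and let $P_\infty$ be the law of
$(g,\sigma,\tau)$. It is the weak limit of the laws of $(g,\sigma,\tau)$ under
$P_L$ along the subsequence.

\begin{lem}\label{L4}
Almost surely, for $\nu$-almost every $\tau$, the conditional law of $\sigma$
given $\tau$ under $\nu$ is a $\tau$-ordered Gibbs state for $g$. Under
$P_\infty$, $\tau$ is uniform and independent of $g$, and
$P_\infty\{\sigma_x\neq\tau_x\}\leq0.01$.
\end{lem}

\noindent{\bf Proof.}
The event ${\cal B}_N(x)$ in $\Z^d$ depends on finitely many spins. For a
periodic configuration and large $L$ it implies the same event in $T_L$. So
(\ref{BN}) holds for $P_\infty$, and (O2) follows by the Borel--Cantelli lemma.

If $x\in I(\gamma)$, then ${\cal B}_{|\gamma|}(x)$ occurs, by (F1) and (F2).
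Consider the local event that $\sigma_x\neq\tau_x$ and $x$ lies inside no
contour with at most $R$ edges. By Proposition \ref{P1} its
$P_L$-probability is at most $10^{-3}\sum_{N>R}e^{-\sqrt N}+o(1)$. Let
$L\to\infty$. Then $R\to\infty$ gives (O1), and $R=0$ gives the bound $0.01$.

Next we verify the DLR equations. Fix a finite box $\Lambda$. Let $\pi_g$ be
the kernel which resamples the spins in $\Lambda$ from their conditional Gibbs
law, keeping the other spins and $\tau$ fixed. Let $\sigma$ have law $\mu_L$,
and let $\tilde\sigma$ be the resampled configuration on $T_L$. It also has
law $\mu_L$, so both are regular with probability $1-o(1)$. In that case the
interiors of the contours which they do not share lie within
$\ell^\infty$-distance $L/10+3$ of $\Lambda$. Evaluating (\ref{tau}) at a more
distant site of each layer shows that $\tau(\tilde\sigma)=\tau(\sigma)$. Thus
for every local function $f(\sigma,\tau)$
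\[
\EE\,|\nu_L(f-\pi_gf)|\to0 .
\]
The expression under the expectation is a bounded continuous function of
$(g,\nu_L)$. Hence almost surely $\nu(f)=\nu(\pi_gf)$ for all $\Lambda$ and
$f$. This proves the first statement.

The law $P_\infty$ inherits from $P_L$ the invariance under translations, and
under (\ref{flip}) for a finite union of layers, with the corresponding
macro-spins reversed. Horizontal translations do not change $\tau$. So for any
cylinder set $S$, the function $P_\infty\{\tau\in S\mid g\}$ is invariant
under horizontal translations of $g$. It is constant, because these act
ergodically on $\PP$. Hence $\tau$ is independent of $g$. Its law is invariant
under reversing any coordinate, so it is uniform.
\hfill$\Box$

\bigskip

\noindent{\bf Proof of part i).}
Write $g^\tau=g^A$, where $A$ is the union of the layers with $\tau_n=-1$, and
write $\tau\sigma=(\tau_x\sigma_x)$. Let $+$ denote $\tau\equiv1$. The map
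$\sigma\mapsto\tau\sigma$ exchanges $\tau$-ordered Gibbs states for $g$ with
$+$-ordered Gibbs states for $g^\tau$. By Lemma \ref{L4}, under $P_\infty$ the
field $g^\tau$ has law $\PP$, and the conditional law of $\tau\sigma$ given
$g^\tau$ is a $+$-ordered Gibbs state. This defines $\rho^+_g$ for almost
every $g$, as a measurable function of $g$.

For arbitrary $\tau$, let $\rho_g^\tau$ be the image of $\rho^+_{g^\tau}$
under $\sigma\mapsto\tau\sigma$. For almost every $g$ it is a $\tau$-ordered
Gibbs state. By Lemma \ref{L3} it is pure, translation covariant, and
independent of the subsequence. For the same reason $\rho_g^{-\tau}$ is its
spin flip when $h=0$. Finally,
\[
\EE\,\rho_g^\tau\{\sigma_x\neq\tau_x\}=\EE\,\rho_g^+\{\sigma_x=-1\}
=P_\infty\{\sigma_x\neq\tau_x\}\leq0.01 .
\]
\hfill$\Box$

\bigskip

We have now identified $P_\infty$: the variables $g$ and $\tau$ are
independent, and $\sigma$ has conditional law $\rho_g^\tau$. In particular the
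laws of $(g,\sigma,\tau)$ under $P_L$ converge along the whole sequence. It
remains to show that for given $g$ the measure $\mu_L$ chooses only one
pattern of macro-spins, or one pair of patterns.

Fix neighbouring layers $n,n'$. Let ${\cal E}$ be the set of the $V=L^k$ edges
of $T_L$ between them. For $e\in{\cal E}$ let $x(e)$ be its endpoint in the
layer $n$. Let $\Phi_e$ be a bounded continuous function of the absolute
values of the Gaussian variables attached to $x(e)$ and to the edges at
$x(e)$. The function $\Phi$ is the same for all $e$. Put
\[
m_\Phi=\frac1V\sum_{e\in{\cal E}}\Phi_e\sigma_e,\qquad
a_\beta(\Phi)=\EE\big[\Phi_e\,\rho_g^+(\sigma_e)\big].
\]
Thus $m=m_1$, and $a_\beta(1)\geq0.96$ by (\ref{ord}).

\begin{lem}\label{L5}
As $L\to\infty$,
\begin{equation}\label{lln}
E_L\big|m_\Phi-a_\beta(\Phi)\,\tau_n\tau_{n'}\big|\to0 .
\end{equation}
Likewise, the average $\bar\sigma_n$ of the spins in the layer $n$ of $T_L$
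satisfies $E_L|\bar\sigma_n-b\tau_n|\to0$, where
$b=\EE\rho_g^+(\sigma_0)\geq0.98$.
\end{lem}

\noindent{\bf Proof.}
Let $Y_R$ be the average of $\Phi_e\sigma_e\tau_n\tau_{n'}$ over the edges with
$x(e)$ in a centred $k$-dimensional box of side $R$. The variable
$m_\Phi\tau_n\tau_{n'}$ is the average of the horizontal translates of $Y_R$
on the torus. Hence the left side of (\ref{lln}) is at most
$E_L|Y_R-a_\beta(\Phi)|$, which tends to $E_\infty|Y_R-a_\beta(\Phi)|$.

The value of $\Phi_e$ is the same for $g$ and $g^\tau$. So under $P_\infty$,
$Y_R$ is distributed as the average of $\Phi_e\sigma_e$ under the stationary
law $\PP(dg)\rho_g^+(d\sigma)$. By the ergodic theorem these averages converge
almost surely as $R\to\infty$. For fixed $g$ the limit is tail measurable in
$\sigma$, so by purity it is a function of $g$ alone. This function is
invariant under horizontal translations, and therefore equals its mean
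$a_\beta(\Phi)$. The second statement is proved in the same way.
\hfill$\Box$

\bigskip

\noindent{\bf Proof of part ii).}
Let $G=V^{-1/2}\sum_{e\in{\cal E}}g_e$. Gaussian integration by parts gives
\begin{equation}\label{ibp}
\beta\varepsilon\sqrt V\ \EE\,{\rm Var}_{\mu_L}(m)=\EE\,[G\,\mu_L(m)]\leq1 .
\end{equation}
Together with (\ref{lln}) this yields
\begin{equation}\label{frozen}
\EE\,{\rm Var}_{\mu_L}(\tau_n\tau_{n'})\to0 .
\end{equation}
So almost surely all the products $\tau_n\tau_{n'}$ are constant under $\nu$.
In other words, $\nu$ is carried by one pattern $\tau$ and its negative. If
$h=0$, the two have equal weight by the spin flip symmetry. If $h>0$, repeat
(\ref{ibp}) with the variables $g_x$ of the layer $n$. This gives
$\EE\,{\rm Var}_{\mu_L}(\bar\sigma_n)\leq(\beta h\sqrt V)^{-1}$, and by Lemma
\ref{L5} each $\tau_n$ is constant under $\nu$.

In both cases Lemmas \ref{L3} and \ref{L4} show that the $\sigma$-marginal of
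$\nu$ is $\Gamma_g^\tau$, where $\tau$ is sampled from $\nu$. By Lemma
\ref{L4} this $\tau$ is uniform and independent of $g$. All subsequential
limits of $(g,\mu_L)$ thus have the stated law.
\hfill$\Box$

\bigskip

\noindent{\bf Proof of Corollary \ref{C}.}
Let $g,\tau,\tau'$ be independent, with $\tau$ and $\tau'$ uniform. For a
vertical edge $e=\{x,y\}$ put $\tau_e=\tau_x\tau_y$. We have
$\Gamma_g^\tau(\sigma_e)=\rho_g^\tau(\sigma_e)$. By (\ref{ord}) and Markov's
inequality, $\tau_e\rho_g^\tau(\sigma_e)<1/2$ with probability at most $0.08$.
Since $\tau_e\neq\tau'_e$ with probability $1/2$, the event
\[
|\Gamma_g^\tau(\sigma_e)-\Gamma_g^{\tau'}(\sigma_e)|\geq1
\]
has probability at least $0.34$. The triple $(g,\tau,\tau')$ is ergodic under
the translations of $\Z^d$, since $g$ is mixing and $(\tau,\tau')$ is ergodic.
So almost surely this event holds for a positive density of edges.

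Let $O$ be an open set of measures, and let $B$ be the set of those $g$ for
which $\mu_{L_j}\in O$ only finitely often. The first marginal of $(g,\mu_L)$
does not depend on $L$, so the convergence in part ii) remains true after
restriction to $\{g\in B\}$. Hence
\[
\EE\,[{\bf 1}_B\,\kappa_g(O)]\leq
\liminf_{j\to\infty}\PP\{g\in B,\ \mu_{L_j}\in O\}=0 .
\]
Letting $O$ run through a countable base proves the last statement.
\hfill$\Box$

\subsection{Proof of Theorem \ref{T} for two temperatures.}

Let $X_\beta$ be the sign of $\mu_{L,\beta}(m)$. By (\ref{frozen}),
$|\mu_L(\tau_n\tau_{n'})|\to1$ in probability. With (\ref{lln}) this gives
\begin{equation}\label{X}
E_L\big|m_\Phi-a_\beta(\Phi)X_\beta\big|^2\to0
\end{equation}
for every $\Phi$. This proves the first statement of part iii).

To prove (\ref{chaos}) we correlate $X_\beta$ with two sums of couplings, and
show that the ratio of the two correlations depends on $\beta$. The first sum
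is $G$.

\begin{lem}\label{L6}
We have $\liminf_{L\to\infty}\EE\,[G X_\beta]>0$.
\end{lem}

\noindent{\bf Proof.}
Let $Z_\pm$ be the partition function restricted to $\{\pm m\geq1/2\}$, and put
\[
Y=\frac{\log Z_+-\log Z_-}{\beta\varepsilon\sqrt V}.
\]
By (\ref{X}), the sign of $Y$ equals $X_\beta$ with probability $1-o(1)$. If
$A$ is the layer $n$, then $Z_-(g)=Z_+(g^A)$. So Lemma \ref{L1} gives
$\EE Y^2\leq C$.

Decompose $g$ into $G$ and the orthogonal component $g^\perp$, which is
independent of $G$. For fixed $g^\perp$,
\[
\frac{\partial Y}{\partial G}
=\mu_L(m\mid m\geq1/2)-\mu_L(m\mid m\leq-1/2)\geq1 .
\]
Hence $Y$ has the sign of $G-G^*$, where $G^*$ is a function of $g^\perp$ and
$|G^*|\leq|G|+|Y|$. With $p$ the standard Gaussian density, we get
$\EE\,[G\,{\rm sign}\,Y]=2\,\EE\,p(G^*)\geq c$.
\hfill$\Box$

\bigskip

Let $\chi:{\bf R}\to[0,1]$ be even and continuous, with compact support. For
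$e\in{\cal E}$ and $x=x(e)$ put
\[
\psi_e=\chi(g_x)\prod_{f\ni x,\ f\neq e}\chi(g_f).
\]
This does not depend on any of the variables $g_{e'}$, $e'\in{\cal E}$. We fix
$\chi$ so that $\EE\psi_e\geq1/2$. Then (\ref{ord}) gives
\begin{equation}\label{psi}
a_\beta(\psi)\geq\EE\psi_e-0.04>0 .
\end{equation}
We shall use the functions $\Phi_e=\varphi(g_e)\psi_e$, where $\varphi$ is
even and smooth, with compact support.

\begin{lem}\label{L7}
If $\beta_0\leq\beta<\beta'$, then there is such a $\Phi$ with
\[
\frac{a_\beta(\Phi)}{a_\beta(1)}\neq\frac{a_{\beta'}(\Phi)}{a_{\beta'}(1)} .
\]
\end{lem}

\noindent{\bf Proof.}
Multiply $\rho_g^+$ by $e^{-\beta\varepsilon g_e\sigma_e}$ and normalize. The
result is a $+$-ordered Gibbs state for the disorder in which $g_e$ is
replaced by $0$. By Lemma \ref{L3} it does not depend on $g_e$. Write
$\tanh U$ for the mean of $\sigma_e$ in this state. Then $U$ is independent of
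$g_e$, and
\[
\rho_g^+(\sigma_e)=\tanh(U+\beta\varepsilon g_e).
\]
When $\psi_e\neq0$, the field and the other couplings at $x(e)$ are bounded by
a constant. The DLR equation at $x(e)$ then bounds $|U|$ by a constant
depending on $\beta$ and $\chi$.

Since $\varphi$ and $p$ are even, we have
$a_\beta(\Phi)=\int\varphi\,w_\beta\,p\,dt$, where $w_\beta$ is the even part
of $t\mapsto\EE[\psi_e\tanh(U+\beta\varepsilon t)]$. Explicitly,
\begin{align*}
w_\beta(t)&=\EE\left[\frac{\psi_e\sinh2U}
{2\cosh(U+\beta\varepsilon t)\cosh(U-\beta\varepsilon t)}\right]\\
&=\EE\left[\frac{\psi_e\sinh2U}{\cosh2U+\cosh2\beta\varepsilon t}\right].
\end{align*}
If the lemma were false, then $w_\beta$ would be a constant multiple of
$w_{\beta'}$ on the real line.

Because $U$ is bounded where $\psi_e\neq0$, the function $w_\beta$ is
holomorphic in the union of the strip
$|{\rm Im}\,t|<\pi/(2\beta\varepsilon)$ and a half-plane ${\rm Re}\,t>B$. It
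is bounded in every narrower strip, and tends to $0$ as $t\to+\infty$. The
same holds for $\beta'$, and we may use the same $B$.

Put $y=\pi/(2\beta'\varepsilon)<\pi/(2\beta\varepsilon)$. In the half-plane,
$w_{\beta'}$ has period $2iy$. By analytic continuation so does $w_\beta$.
Thus
\[
w_\beta(t+iy)=w_\beta(t-iy)
\]
for real $t>B$. Both sides are holomorphic near the real axis, so they agree
there. The restriction of $w_\beta$ to $|{\rm Im}\,t|\leq y$ therefore extends
periodically to a bounded entire function. By Liouville's theorem
$w_\beta\equiv0$. But $\int w_\beta\,p\,dt=a_\beta(\psi)>0$ by (\ref{psi}).
\hfill$\Box$

\bigskip

We can now finish the proof of (\ref{chaos}). Assume $\beta<\beta'$, take
$\Phi$ from Lemma \ref{L7}, and define the second sum
\[
G_\Phi=\frac1{\sqrt V}\sum_{e\in{\cal E}}\psi_e
\big(g_e\varphi(g_e)-\varphi'(g_e)\big).
\]
Given the $\psi_e$, its terms are independent, centred and bounded. So
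$\EE G_\Phi^2$ is bounded uniformly in $L$. Integration by parts in the
variables $g_e$, $e\in{\cal E}$, gives
\begin{align*}
\EE\,[G_\Phi\,\mu_L(m)]&=\beta\varepsilon\sqrt V\
\EE\,{\rm Cov}_{\mu_L}(m,m_\Phi),\\
\EE\,[G\,\mu_L(m_\Phi)]&=\beta\varepsilon\sqrt V\
\EE\,{\rm Cov}_{\mu_L}(m,m_\Phi)
+V^{-3/2}\sum_{e\in{\cal E}}\EE\,[\psi_e\varphi'(g_e)\mu_L(\sigma_e)].
\end{align*}
The last term is $O(V^{-1/2})$. Comparing the two lines and using (\ref{X}),
we obtain
\begin{equation}\label{ratio}
\EE\,[G_\Phi X_\beta]=\frac{a_\beta(\Phi)}{a_\beta(1)}\,\EE\,[GX_\beta]+o(1),
\end{equation}
and the same relation holds for $\beta'$.

Suppose that $\PP\{X_\beta\neq X_{\beta'}\}\to0$ along a subsequence. By the
Cauchy--Schwarz inequality, replacing $X_{\beta'}$ by $X_\beta$ changes the
expectations in the relation for $\beta'$ by $o(1)$. Subtracting the two
relations gives
\[
\left(\frac{a_\beta(\Phi)}{a_\beta(1)}
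-\frac{a_{\beta'}(\Phi)}{a_{\beta'}(1)}\right)\EE\,[GX_\beta]\to0 ,
\]
which contradicts Lemmas \ref{L6} and \ref{L7}. Both signs are nonzero with
probability $1-o(1)$, so (\ref{chaos}) follows. The theorem is proved.
\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{AW} M. Aizenman and J. Wehr, Rounding effects of quenched randomness
on first-order phase transitions. {\it Comm. Math. Phys.} 130 (1990).

\bibitem{vdB} J. van den Berg, A uniqueness condition for Gibbs measures, with
application to the 2-dimensional Ising antiferromagnet. {\it Comm. Math.
Phys.} 152 (1993).

\bibitem{BEN} A. Bovier, A. C. D. van Enter and B. Niederhauser, Stochastic
symmetry-breaking in a Gaussian Hopfield model. {\it J. Stat. Phys.} 95
(1999).

\bibitem{BM} A. J. Bray and M. A. Moore, Chaotic nature of the spin-glass
phase. {\it Phys. Rev. Lett.} 58 (1987).

\bibitem{Ch} J. T. Chalker, On the lower critical dimensionality of the Ising
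model in a random field. {\it J. Phys. C} 16 (1983).

\bibitem{DZ} J. Ding and Z. Zhuang, Long range order for random field Ising
and Potts models. {\it Comm. Pure Appl. Math.} 77 (2024).

\bibitem{EA} S. F. Edwards and P. W. Anderson, Theory of spin glasses. {\it J.
Phys. F} 5 (1975).

\bibitem{ENS} A. C. D. van Enter, K. Neto\v cn\'y and H. G. Schaap, On the
Ising model with random boundary condition. {\it J. Stat. Phys.} 118 (2005).

\bibitem{FFS} D. S. Fisher, J. Fr\"ohlich and T. Spencer, The Ising model in a
random magnetic field. {\it J. Stat. Phys.} 34 (1984).

\bibitem{FH} D. S. Fisher and D. A. Huse, Absence of many states in realistic
spin glasses. {\it J. Phys. A} 20 (1987).

\bibitem{K} C. K\"ulske, Metastates in disordered mean-field models: random
field and Hopfield models. {\it J. Stat. Phys.} 88 (1997).

\bibitem{NS1} C. M. Newman and D. L. Stein, Multiple states and thermodynamic
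limits in short-ranged Ising spin-glass models. {\it Phys. Rev. B} 46 (1992).

\bibitem{NS0} C. M. Newman and D. L. Stein, Spin-glass model with
dimension-dependent ground state multiplicity. {\it Phys. Rev. Lett.} 72
(1994).

\bibitem{NS2} C. M. Newman and D. L. Stein, Metastate approach to
thermodynamic chaos. {\it Phys. Rev. E} 55 (1997).

\bibitem{NS3} C. M. Newman and D. L. Stein, Simplicity of state and overlap
structure in finite-volume realistic spin glasses. {\it Phys. Rev. E} 57
(1998).

\bibitem{P} D. Panchenko, Chaos in temperature in generic $2p$-spin models.
{\it Comm. Math. Phys.} 346 (2016).

\bibitem{V} R. Vershynin, {\it High-Dimensional Probability.} Cambridge
University Press, 2018.

\bibitem{WF} O. L. White and D. S. Fisher, Scenario for spin-glass phase with
infinitely many states. {\it Phys. Rev. Lett.} 96 (2006).

\end{thebibliography}

\end{document}
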